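\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\hM}{\hat{\mathcal{M}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\RP}{\mathbf{RP}}

\begin{document}

\title[Systole, scalar curvature and extinction]
{Estimates for the systole of $3$--manifolds with positive scalar
curvature and large spherical summands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C21; Secondary 53C23, 53E20}
\keywords{Systole, Scalar curvature, Ricci flow, Finite extinction,
Spherical space forms}

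\begin{abstract}
We show that every metric with scalar curvature at least $6$ on a
spherical space form $\Sp^3/\Gamma$ has a noncontractible loop of
length at most $C\,|\Gamma|^{-1/3}$. We also show that on lens spaces
the round metric can fail to be extremal by a power of $|\Gamma|$.
\end{abstract}

\maketitle

\section{Introduction}

How long can the shortest noncontractible loop be in a closed
$3$--manifold with scalar curvature $R\geq 6$? Its length is the
systole, $\sys(M,g)$. For manifolds with a spherical summand, a
universal bound goes back to Gromov and Lawson, \cite{GL}. Bray,
Brendle, Eichmair and Neves, \cite{BBEN}, proved that $\sys\leq\pi$
when $M$ contains a projective plane, with equality for the round
$\RP^3$. Recently Chow and Wan, \cite{CW}, used the Ricci flow to
extend this bound to all spherical space forms with nontrivial
fundamental group.

These bounds do not improve as the group grows, whereas the round lens
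space $L(p,q)$ has systole $2\pi/p$. This leaves two questions. Does
$R\geq6$ force the systole of $\Sp^3/\Gamma$ to go to zero as
$|\Gamma|\to\infty$? And is the round metric extremal, as it is on
$\RP^3$, and as it is for the Yamabe invariant (see \cite{Lo},
\cite{MWYZ})? As far as we know, both were open. One difficulty is that
$R\geq 6$ bounds neither the volume nor the number of small balls that
fit in a unit ball, so the packing argument used for positive Ricci
curvature is not available. In this note we answer the first question
positively and the second negatively.

Throughout, $M$ is a closed connected orientable $3$--manifold whose
prime decomposition contains a spherical space form $\Sp^3/\Gamma$, and
$N=|\Gamma|\geq2$.

\begin{theorem}\label{t:main}
There is a universal constant $C$ so that every metric $g$ on $M$ with
$R\geq6$ satisfies
\begin{equation}\label{e:main}
\sys(M,g)\leq C\,N^{-1/3}\,.
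\end{equation}
\end{theorem}

\begin{theorem}\label{t:lower}
There are universal constants $c,C>0$ so that the following hold.
\begin{enumerate}
\item If $q<p$ are consecutive Fibonacci numbers and $p$ is large, then
$L(p,q)$ has a metric with $R\geq6$ and $\sys\geq c\,p^{-\sqrt3/2}$,
invariant under the standard action of the $2$--torus.
\item Every metric with $R\geq 6$ on a lens space $L(p,q)$, $p\geq2$,
that is invariant under this action has $\sys\leq C\,p^{-\sqrt3/2}$.
\end{enumerate}
\end{theorem}

Thus the largest possible systole decays polynomially in $N$, but in
general more slowly than the round one. The best exponent in
\eqref{e:main} lies between $1/3$ and $\sqrt3/2$. We do not determine
it, except for metrics with torus symmetry.

Our proof of Theorem \ref{t:main} integrates a differential inequality
along the Ricci flow, as Colding and
Minicozzi did for finite extinction, \cite{CM1}; see also Perelman,
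\cite{Pe2}. They fix a topologically nontrivial family, measure its
largest member, and bound the rate of change of the resulting width
along the Ricci flow. Integrating gives a relation between the initial
metric and the extinction time. Their family is a sweep--out by
$2$--spheres, measured by area. Our quantity is the supremum of the
entropy of an equivariant partition of
unity on a covering space.

Let $\cM$ be a singular Ricci flow starting at $(M,g)$, in the sense of
Kleiner and Lott, \cite{KL2}. Let $\hM\to\cM$ be a regular covering
with deck group $\Gamma$ whose initial time slice $\hat M$ is
connected. Write $d$ for the distance in $\hat M$ at time zero and set
\begin{equation}
\delta=\min\,\{\,d(x,\gamma x)\,:\,x\in\hat M,\ \gamma\neq1\,\}
\geq\sys(M,g)\,.
\end{equation}
Given $\rho>0$, choose finitely many smooth positive functions $u_i$
and points $y_i$ on $\hat M$, indexed by pairs $i=(a,\gamma)$ with
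$\gamma\in\Gamma$, so that $u_{a,\gamma}=u_{a,1}\circ\gamma^{-1}$,
$y_{a,\gamma}=\gamma\,y_{a,1}$, and
\begin{equation}\label{e:partition}
\sum_i u_i=1\,,\qquad \sum_i u_i(x)\,d(x,y_i)\leq\rho
\quad\text{for all }x\in\hat M\,.
\end{equation}
(Lift a fine partition of unity on $M$ and mix it with a small multiple
of the uniform one.) Extend the $u_i$ to $\hM$ by the heat equation and
put $v_a=\sum_\gamma u_{a,\gamma}$. We define the width $W$ by
\begin{equation}\label{e:width}
W(t)=\sup_{\hM_t}H\,,\qquad\text{where}\quad
H=-\sum_{a,\gamma}u_{a,\gamma}\log\frac{u_{a,\gamma}}{v_a}\,.
\end{equation}
Here $0\leq H\leq\log N$. One can think of $H(x)$ as the uncertainty
about the sheet of $\hat M$ from which the heat arriving at $x$ came.

\begin{theorem}\label{t:upper}
For $t\geq\rho^2$ the width satisfies, in the integrated sense,
\begin{equation}\label{e:di}
\frac{d}{dt}\,W(t)\leq
\min\left\{\frac{3}{2t}\,,\ \frac{90}{\delta^{1/2}\,t^{3/4}}\right\}\,.
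\end{equation}
Moreover, $W(\rho^2)\to0$ as $\rho\to0$.
\end{theorem}

The $3/2$ in \eqref{e:di} is half the dimension and is responsible for
the exponent in \eqref{e:main}. The value $90$ plays no role. What
matters is that the second bound is integrable at $t=0$ and does not
involve $N$.

When the summand $\Sp^3/\Gamma$ shrinks to a point, its $N$ sheets can
no longer be told apart and the width reaches $\log N$. Integrating
\eqref{e:di} then gives the next theorem, which has no curvature
assumption.

\begin{theorem}\label{t:ext}
Let $N\geq3$ and let $g$ be any metric on $M$. Suppose that, for all
sufficiently small surgery parameters, the Ricci flow with surgery
starting at $g$ is extinct by time $T$. Then, for a universal constant
$C$,
\begin{equation}\label{e:ext}
\sys(M,g)\leq C\,N^{-1/3}\,\sqrt T\,.
\end{equation}
\end{theorem}

If $R\geq6$, then the maximum principle for the scalar curvature allows
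us to take $T=1/4$. This gives Theorem \ref{t:main} for $N\geq3$, and
the case $N=2$ is the result of \cite{BBEN} quoted above. By
\cite{CM1}, \cite{Pe2}, some finite $T$ exists for every metric when
$M$ has no aspherical summands.

A closed orientable $3$--manifold with positive scalar curvature is a
connected sum of spherical space forms and copies of $\Sp^2\times\Sp^1$,
\cite{Pe1}. Only finitely many space forms have a group of a given
order, so we get:

\begin{corollary}\label{c:finite}
For each $\sigma>0$, only finitely many prime manifolds occur as
summands of closed orientable $3$--manifolds with $R\geq6$ and
$\sys\geq\sigma$.
\end{corollary}

Finiteness of this kind was proved by Bessi\`eres, Besson and Maillot,
\cite{BBM}, under bounds on the sectional curvature and the injectivity
radius; their result also covers open manifolds. In the closed case,
Corollary \ref{c:finite} shows that a bound on the systole is enough.

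\section{Upper bounds for the rate of change of entropy}\label{s:heat}

A singular Ricci flow is a smooth $4$--manifold with a time function, a
time vector field $\partial_t$, and metrics on the time slices that
satisfy the Ricci flow equation. The slices need not be compact. On a
bounded time interval it has the following two properties, which pass
to the finite cover $\hM$; see definition 1.6 and section 5 of
\cite{KL2}.
\begin{itemize}
\item The scalar curvature is bounded below and proper. We fix a
constant $K$ with $Q=R+K\geq1$.
\item Each point $x$ has a relatively compact backward parabolic
neighborhood of radius $c\,Q(x)^{-1/2}$ (cut off at time zero) on which
the curvature is at most $c^{-2}Q(x)$. Here $c>0$ does not depend on $x$.
\end{itemize}
Write $\Box=\partial_t-\Delta$. Since $\Box Q=2|\Ric|^2\geq0$, the
function $Q$ is a barrier at the singularities.

\begin{lemma}\label{l:mp}
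Let $w$ be a smooth function on $\hM_{[t_1,t_2]}$ with
$w\leq C\,Q^{1/2}$ for some $C$. Suppose that $\Box w\leq b(t)$, where
$b$ is integrable and is continuous for $t>t_1$. Then
\begin{equation}
w\leq\sup_{\hM_{t_1}}w+\int_{t_1}^t b\,.
\end{equation}
\end{lemma}

\begin{proof}
For $\epsilon>0$, the function
$w-\int_{t_1}^tb-\epsilon\,Q-\epsilon\,(t-t_1)$ attains its maximum
because $Q$ is proper. It is a strict subsolution, so the maximum is at
time $t_1$. Now let $\epsilon\to0$.
\end{proof}

The proof uses the differential inequality only at points where $w$ is
larger than the asserted bound.

Every smooth function $f$ on $\hat M$ extends to a bounded solution of
$\Box f=0$ on $\hM$; compare \cite{La}. To see this, cover $\{Q\leq j\}$
by finitely many compact product regions lying over consecutive short
time intervals. Solve the Dirichlet problem on these in turn, extending
by zero at each step. The results are bounded by $\max|f|$, so by
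interior estimates a subsequence converges as $j\to\infty$.

By Lemma \ref{l:mp}, the bounded extension is unique, and inequalities
between initial data are preserved. In particular, the $u_i$ remain
equivariant, have a positive lower bound, and sum to one.

The next lemma is known for smooth flows. Part (2) is Hamilton's
estimate, \cite{Ha2}, in the form given for the Ricci flow by Zhang,
\cite{Zh}. Parts (3) and (4) are discrete versions of Bamler's integral
bounds for the gradient of the heat kernel; see section 4 of \cite{B}.
Set $\xi_i=\nabla\log u_i$.

\begin{lemma}\label{l:heat}
Let $f$ be a bounded solution of $\Box f=0$ with smooth initial data.
\begin{enumerate}
\item $|\nabla f|\leq\max_{\hat M}|\nabla f|$.
\item If $0<\min_{\hat M}f$ and $f\leq1$, then
$t\,|\nabla\log f|^2\leq-\log f$.
\item $P:=\sum_iu_i\,|\xi_i|^2\leq 3/(2t)$.
\item $\sum_iu_i\,|\xi_i|^4\leq36/t^2$.
\end{enumerate}
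\end{lemma}

\begin{proof}
Along the Ricci flow, the Bochner formula reads
$\Box|\nabla f|^2=-2|\nabla^2f|^2$. It follows that
$(1+|\nabla f|^2)^{1/2}$ is a subsolution. The interior gradient
estimate on the parabolic neighborhoods above bounds it by
$C\,Q^{1/2}$, so Lemma \ref{l:mp} gives (1). Consequently, all of the
functions to which we apply Lemma \ref{l:mp} from now on are bounded
above.

For positive $f$ we have
\begin{equation}\label{e:bochner}
\Box\,(f\log f)=-\frac{|\nabla f|^2}{f}\,,\qquad
\Box\,\frac{|\nabla f|^2}{f}=-2f\,|\nabla^2\log f|^2\,.
\end{equation}
Thus $t\,|\nabla f|^2/f+f\log f$ is a subsolution. It is nonpositive at
$t=0$, and (2) follows.

Since $\sum u_i=1$, we have $\sum u_i\,\Delta\log u_i=-P$. The
Cauchy--Schwarz inequality gives
$P^2\leq3\sum u_i\,|\nabla^2\log u_i|^2$, so by \eqref{e:bochner}
\begin{equation}
\Box P\leq-\tfrac23\,P^2\,.
\end{equation}
The function $P-3/(2t)$ is negative for small $t$ and is a subsolution
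wherever it is positive. This gives (3).

To get (4), fix a point, a unit vector $e$ at that point, and
$\lambda>0$. Let $f$ be the sum of those $u_i$ for which
$\langle\xi_i,e\rangle\geq\lambda$ at this point. There
$\langle\nabla f,e\rangle\geq\lambda f$, so $f\leq e^{-t\lambda^2}$ by
(2). The same holds with $-e$ in place of $e$. Hence
\begin{equation}
\sum_iu_i\,\langle\xi_i,e\rangle^4\leq
2\int_0^\infty4\lambda^3\,e^{-t\lambda^2}\,d\lambda=\frac4{t^2}\,.
\end{equation}
Finally, $|\xi|^4\leq3\sum_k\langle\xi,e_k\rangle^4$ for an orthonormal
basis $e_1,e_2,e_3$.
\end{proof}

We can now estimate the rate of change of $H$. At a given point, choose
for each $a$ an element $\gamma_a$ that maximizes $u_{a,\gamma}$, and
set
\begin{equation}
\omega_a=v_a-u_{a,\gamma_a}\,,\qquad\omega=\sum_a\omega_a\,.
\end{equation}
Thus $\omega$ is the chance of error for the best guess of the sheet.

\begin{lemma}\label{l:rate}
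At every point with $t>0$,
\begin{equation}\label{e:rate}
\Box H\leq\min\left\{\frac3{2t}\,,\ \frac{17\,\omega^{1/2}}{t}\right\}\,.
\end{equation}
\end{lemma}

\begin{proof}
We have $H=\sum_av_a\log v_a-\sum_iu_i\log u_i$. By \eqref{e:bochner},
\begin{equation}\label{e:boxH}
\Box H=P-\sum_a\frac{|\nabla v_a|^2}{v_a}
=\sum_a\,\min_{\zeta}\,\sum_\gamma u_{a,\gamma}\,|\xi_{a,\gamma}-\zeta|^2\,,
\end{equation}
where the minimum is over tangent vectors $\zeta$ and is attained at
$\nabla\log v_a$. The first bound follows from Lemma \ref{l:heat}(3).

For the second, we choose $\zeta$ for each $a$. If
$\omega_a\leq u_{a,\gamma_a}$, take $\zeta=\xi_{a,\gamma_a}$. The $a$-th
term in \eqref{e:boxH} is then at most
\begin{equation}
2\sum_{\gamma\neq\gamma_a}u_{a,\gamma}\,|\xi_{a,\gamma}|^2
+2\,\omega_a\,|\xi_{a,\gamma_a}|^2\,.
\end{equation}
Otherwise $v_a<2\,\omega_a$, and we take $\zeta=0$. Altogether, we get
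$\Box H\leq\sum_iw_i\,|\xi_i|^2$ for weights with $0\leq w_i\leq2u_i$
and $\sum_iw_i\leq4\omega$. By the Cauchy--Schwarz inequality and Lemma
\ref{l:heat}(4),
\begin{equation}
\Box H\leq(4\omega)^{1/2}\,\Big(2\sum_iu_i\,|\xi_i|^4\Big)^{1/2}
\leq\frac{17\,\omega^{1/2}}{t}\,.
\end{equation}
\end{proof}

\section{Short loops from finite extinction}

The systole enters through the next lemma, which says that the sheet
can be guessed correctly until $t$ is comparable to $\delta^2$. Its
first step is a version of Bamler's concentration bound, section 3 of
\cite{B}. The argument here uses distances only at time zero, so it is
not affected by the singularities.

\begin{lemma}\label{l:conc}
If $t\geq\rho^2$, then $\omega\leq28\,\sqrt t/\delta$ on $\hM_t$.
\end{lemma}

\begin{proof}
For each index $j$, choose a smooth function $\phi_j$ on $\hat M$ with
$|\phi_j-d(\cdot,y_j)|\leq\rho$ and $|\nabla\phi_j|\leq2$. Extend it by
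the heat equation and set $m=\sum_ju_j\,\phi_j$. By
\eqref{e:partition}, $m\leq2\rho$ at time zero. By parts (1) and (3) of
Lemma \ref{l:heat},
\begin{equation}
\Box m=-2\sum_j\langle\nabla u_j,\nabla\phi_j\rangle
\leq4\sum_ju_j\,|\xi_j|\leq4\,\Big(\frac3{2t}\Big)^{1/2}\,.
\end{equation}
Lemma \ref{l:mp} gives $m\leq2\rho+10\sqrt t$.

The function $\sum_iu_i\,d(y_i,y_j)$ solves the heat equation. By
\eqref{e:partition} and the triangle inequality, it is at most
$\phi_j+2\rho$ at time zero, and hence at all times. Therefore
\begin{equation}
\sum_{i,j}u_i\,u_j\,d(y_i,y_j)\leq m+2\rho\leq14\sqrt t\,.
\end{equation}
So, at each point of $\hM_t$, there is a $j$ with
$\sum_iu_i\,d(y_i,y_j)\leq14\sqrt t$. By the definition of $\delta$, for
each $a$ at most one of the points $y_{a,\gamma}$ has distance less
than $\delta/2$ from $y_j$. It follows that
\begin{equation}
\omega\leq\sum_{d(y_i,y_j)\geq\delta/2}u_i\leq\frac2\delta\cdot14\sqrt t\,.
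\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:upper}]
Since $17\sqrt{28}<90$, Lemmas \ref{l:rate} and \ref{l:conc} show that
$\Box H$ is bounded by the right side of \eqref{e:di} for
$t\geq\rho^2$. Lemma \ref{l:mp} then gives \eqref{e:di}.

For the last claim we use Fano's inequality. Let
$h(s)=-s\log s-(1-s)\log(1-s)$. A probability vector with $N$ entries,
one of which is $1-s$, has entropy at most $h(s)+s\log N$. Apply this
to $(u_{a,\gamma}/v_a)_\gamma$, multiply by $v_a$, and sum over $a$.
Since $h$ is concave, we get
\begin{equation}
H\leq h(\omega)+\omega\log N\,.
\end{equation}
At time $\rho^2$ we have $\omega\leq28\rho/\delta$, so $W(\rho^2)\to0$
as $\rho\to0$.
\end{proof}

We also need a covering to which Theorem \ref{t:upper} can be applied.
It is provided by the following proposition, which is proved in Section
\ref{s:summand}.

\begin{proposition}\label{p:cover}
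Under the hypotheses of Theorem \ref{t:ext}, there is a singular Ricci
flow $\cM$ starting at $(M,g)$ and a regular covering $\hM\to\cM$ with
deck group $\Gamma$ and connected initial slice with the following
property. For some $0\leq t_0<T'\leq T$, there are compact connected
$\Gamma$--invariant components $X_t$ of $\hM_t$, $t_0\leq t<T'$, whose
diameters go to zero as $t\to T'$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:ext}]
Fix $\rho$ with $\rho^2<T'$ and choose points $x_t\in X_t$. We have
$u_{a,\gamma}(x_t)=u_{a,1}(\gamma^{-1}x_t)$ and $\gamma^{-1}x_t\in X_t$.
The $u_i$ have bounded gradients and a positive lower bound, so
$u_{a,\gamma}(x_t)/v_a(x_t)\to1/N$ as $t\to T'$. Hence
$H(x_t)\to\log N$.

Integrating \eqref{e:di} from $\rho^2$ to $t$, letting $t\to T'$, and
then letting $\rho\to0$ gives
\begin{equation}\label{e:int}
\log N\leq\int_0^T\min\left\{\frac3{2t}\,,\
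\frac{90}{\delta^{1/2}\,t^{3/4}}\right\}dt\,.
\end{equation}
If $T\geq\delta^2$, then use the second bound up to time $\delta^2$ and
the first one afterwards. This yields
$\log N\leq360+\frac32\log(T/\delta^2)$, that is,
\begin{equation}
\delta\leq e^{120}\,N^{-1/3}\,\sqrt T\,.
\end{equation}
If $T<\delta^2$, then \eqref{e:int} gives
$1\leq\log N\leq360\,(T/\delta^2)^{1/4}$. In this case $N\leq e^{360}$
and $\delta\leq360^2\sqrt T$, so
$\delta\leq360^2\,e^{120}\,N^{-1/3}\sqrt T$. Since
$\sys(M,g)\leq\delta$, the theorem follows.
\end{proof}

\section{Following a summand through the singularities}\label{s:summand}

It remains to prove Proposition \ref{p:cover}. When $M$ is itself a
space form, the shrinking component was described by Bamler and Kleiner,
\cite{BK2}. The argument below also covers reducible $M$.

Rescale $g$ so that it is normalized. We use the following facts about
Perelman's Ricci flow with surgery; see sections 3 and 4 of \cite{Pe1}
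and sections 67--73 of \cite{KL1}. There is an $r>0$, independent of
the surgery parameter, so that $R<r^{-2}$ at time zero and so that the
following hold up to time $T$.
\begin{itemize}
\item[(a)] A component of a time slice on which $R\geq r^{-2}$ is
covered by canonical neighborhoods. It is therefore either
diffeomorphic to one of $\Sp^3$, $\RP^3$, $\RP^3\#\RP^3$,
$\Sp^2\times\Sp^1$, or it is almost round. In the latter case
$\Ric\geq R/4$ and $\max R\leq2\min R$.
\item[(b)] At a singular time, a component is either discarded entirely,
in which case $R>r^{-2}$ on it shortly before, or it is recovered from
post--surgery components by taking connected sums of these with each
other and with copies of $\RP^3$ and $\Sp^2\times\Sp^1$.
\end{itemize}
We also use two results on singular flows.
\begin{itemize}
\item[(c)] Let $\cM^j$ be flows with surgery starting at $g$ whose
surgery parameters go to zero. After passing to a subsequence, there is
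a singular Ricci flow $\cM$ starting at $g$, together with
time--preserving diffeomorphisms between open subsets of $\cM^j$ and
$\cM$. For any $\bar t$ and $\bar R$, and for $j$ large, these open sets
contain $\{t\leq\bar t,\ R\leq\bar R\}$ on both sides, and the two
metrics become arbitrarily close in $C^2$ there. See theorem 1.3 and
section 4 of \cite{KL2}; compare theorem 1.3 of \cite{BK1} and its
addendum.
\item[(d)] In each component of a time slice of $\cM$, all but finitely
many points lie on integral curves of $\partial_t$ that go back to time
zero. This is theorem 1.13 of \cite{KL2}.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{p:cover}]
In $\cM^j$, call a component of a time slice marked if it has
$\Sp^3/\Gamma$ as a prime summand. The initial slice is marked. Since
$N\geq3$, it follows from (b) and the uniqueness of the prime
decomposition that a marked component gives rise to a marked one after
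surgery, unless it is discarded. As the flow becomes extinct, there is
a first time $t_j>0$ at which some marked component $Y_j$ has
$R\geq r^{-2}$ everywhere.

By (a), $Y_j$ is almost round, and so it is diffeomorphic to
$\Sp^3/\Gamma$. In particular it contains no neck, and thus it was not
created by a surgery at time $t_j$. It therefore extends smoothly to
slightly earlier times, and the choice of $t_j$ gives
$\min_{Y_j}R=r^{-2}$. Hence
\begin{equation}
R\leq2\,r^{-2}\quad\text{and}\quad\Ric\geq r^{-2}/4\qquad\text{on }Y_j\,.
\end{equation}
These bounds do not depend on $j$. By (c), for large $j$ the image of
$Y_j$ is a compact component $Y$ of a time slice $\cM_{t_0}$ with
positive Ricci curvature. Also by (c), $\cM$ is empty after time $T$.
Since $R$ is proper, $Y$ evolves in $\cM$ by the ordinary Ricci flow
for as long as its curvature is bounded. By Hamilton's theorem,
\cite{Ha1}, it shrinks to a round point at some time $T'\leq T$.

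We next construct the covering. Let $\cB\subset\cM$ be the closed set
of points whose integral curves do not reach time zero. By (d), $\cB$
is locally a finite union of curves, so it has codimension three.
Flowing backward defines a smooth map $F:\cM\setminus\cB\to M$ that is
an embedding on each time slice.

Remove from $Y$ small open balls around the points of $Y\cap\cB$, and
call the result $Y'$. Then $F(Y')$ is a compact domain in $M$ bounded
by $2$--spheres. By van Kampen's theorem, $\pi_1(Y')=\Gamma$ is a free
factor of $\pi_1(M)$. Thus there is a homomorphism
$\pi_1(M)\to\Gamma$ that is the identity on $\pi_1(Y')$. Let
$\hat M\to M$ be the corresponding connected covering. Its pull--back by
$F$ extends across $\cB$, because $\cB$ has codimension three. This
defines $\hM\to\cM$. The preimage of $Y$ is its universal cover, and we
let $X_t$ be the evolution of this preimage.
\end{proof}

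\appendix

\section{Lower bounds for the largest systole}

In this appendix we prove Theorem \ref{t:lower}. Away from the two core
circles, a torus invariant metric on $L(p,q)$ has the form $ds^2+g_s$,
where each $g_s$ is a flat metric on the torus. In this appendix $H$
denotes the mean curvature of these tori with respect to $\partial_s$,
and $\kappa\geq0$ the difference of their principal curvatures. By the
Gauss and Riccati equations,
\begin{equation}\label{e:toric}
R=-2H'-\tfrac32\,H^2-\tfrac12\,\kappa^2\,.
\end{equation}
For $g_s=a^2\,d\theta^2+b^2\,d\varphi^2$, we have $H=(\log ab)'$ and
$\kappa=|(\log(a/b))'|$.

The examples are built from a metric of Kasner type. They make the core
circles long, which is the opposite of the effect of the drawstrings of
Kazaras and Xu, \cite{KX}.

\begin{proof}[Proof of Theorem \ref{t:lower}(1)]
Let $\theta,\varphi\in\mathbf R/\mathbf Z$, and let $\mathbf Z_p$ act
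by $(\theta,\varphi)\mapsto(\theta+1/p,\,\varphi+q/p)$. Set
\begin{equation}
\alpha=\frac{1+\sqrt3}3\,,\qquad\beta=\frac{1-\sqrt3}3\,,\qquad
\eta=p^{-\sqrt3/2}\,.
\end{equation}
For $s\in[\eta,\pi-\eta]$ define
\begin{equation}
a(s)=\epsilon\,\sin^\alpha(s/2)\,\cos^\beta(s/2)\,,\qquad
b(s)=a(\pi-s)\,,
\end{equation}
where $\epsilon$ is chosen so that $a(\eta)=\pi\eta$. Then
$H=\frac23\cot s$ and $\kappa=2/(\sqrt3\,\sin s)$, so $R=2/3$ by
\eqref{e:toric}.

At $s=\eta$, glue in the product of the $\varphi$--circle of length
$b(\eta)$ with a disk of constant curvature $3/\eta^2$ whose boundary
has length $\pi\eta$ and geodesic curvature $1/\eta$. Do the same at
$s=\pi-\eta$ with $\theta$ and $\varphi$ interchanged. The action of
$\mathbf Z_p$ extends freely, and the quotient is $L(p,q)$.

Since $1/\eta>\frac23\cot\eta$, the function $H$ jumps down at both
corners. Thus $R\geq2/3$ holds in \eqref{e:toric} in the sense of
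distributions. The right side of \eqref{e:toric} is concave in
$(\log a,\log b)$, so this inequality is preserved when $\log a$ and
$\log b$ are mollified. Patch the mollified functions to the original
ones where these are smooth. For a small enough mollifier, we get a
smooth invariant metric with $R\geq1/2$ that is $2$--bilipschitz to the
glued one. It therefore suffices to show that the glued metric has
systole at least $c\,\eta$, and then to rescale.

Below, $c$ denotes positive universal constants. The number $\epsilon$
is comparable to $\eta^{1-\alpha}$, and $\eta^{-2/\sqrt3}=p$. Using
$\alpha+\beta=2/3$ and $\alpha-\beta=2/\sqrt3$, we get
\begin{equation}\label{e:ab}
a\,b\geq c\,p\,\eta^2\ \text{ on }[\eta,\pi-\eta]\,,\qquad
b\geq c\,p\,\eta\ \text{ on }[\eta,4\eta]\,.
\end{equation}
Consider a noncontractible loop of length at most $\eta$. Suppose first
that it lies in the solid torus $\{s\leq4\eta\}$. Then $\varphi$ changes
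by at least $1/p$ along it, so its length is at least $c\,\eta$ by
\eqref{e:ab}. The other end is symmetric.

In the remaining case the loop lies in $\{2\eta\leq s\leq\pi-2\eta\}$,
and $a$ and $b$ change by at most a bounded factor along it. Let
$k\not\equiv0$ be its class in $\mathbf Z_p$, and let $\|\cdot\|$ be the
distance to the nearest integer. The partial quotients of the continued
fraction of $q/p$ are bounded, so $\|k/p\|\,\|kq/p\|\geq c/p$; see
chapter 5 of \cite{Ni}. By \eqref{e:ab}, the square of the length of
the loop is at least
\begin{equation}
c\,\big(a^2\,\|k/p\|^2+b^2\,\|kq/p\|^2\big)\geq c\,a\,b/p\geq c\,\eta^2\,.
\end{equation}
\end{proof}

The exponent $\sqrt3/2$ is explained by the proof of the converse. The
bound $H\mu\leq2\pi$ that appears there is a symmetric case of the kind
of inequality proved by Brendle and Hung, \cite{BH}.

\begin{proof}[Proof of Theorem \ref{t:lower}(2)]
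Let $\sigma$ be the systole. The conformal classes of the $g_s$ form a
curve in the hyperbolic plane of curvature $-1$, and this curve has
speed $\kappa$. By \eqref{e:toric} and $R\geq6$,
\begin{equation}
-2H'\geq\tfrac32\,(H^2+4)+\tfrac12\,\kappa^2
\geq\sqrt3\,\kappa\,(H^2+4)^{1/2}\,.
\end{equation}
The function $H$ decreases from $+\infty$ to $-\infty$. The hyperbolic
distance $D$ between the two tori with $H=\pm2\pi/\sigma$ therefore
satisfies
\begin{equation}\label{e:D}
D\leq\frac2{\sqrt3}\int_{-2\pi/\sigma}^{2\pi/\sigma}
\frac{dH}{(H^2+4)^{1/2}}\leq\frac4{\sqrt3}\,\log(1+2\pi/\sigma)\,.
\end{equation}

Let $m_1$ and $m_2$ be the meridians that collapse at the first and the
second core, and let $\mu(s)$ be the length of $m_1$ in $g_s$. We have
$\mu'\leq\mu\,(H+\kappa)/2$. Where $H\geq0$, \eqref{e:toric} then gives
\begin{equation}
(H\mu)'\leq-\mu\,(H-\kappa)^2/4\leq0\,.
\end{equation}
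Since $H\mu\to2\pi$ at the first core, $\mu\leq\sigma$ on the torus
where $H=2\pi/\sigma$.

On that torus, choose a closed geodesic that meets $m_1$ once and whose
component along $m_1$ has length at most $\mu/2$. It generates
$\pi_1(L(p,q))$, so its length is at least $\sigma$. Its component
orthogonal to $m_1$ is thus at least $\sqrt3\,\sigma/2$. Hence the
extremal length $\Ext(m_1)=\mu^2/\mathrm{Area}$ is at most $2/\sqrt3$
there. Likewise, $\Ext(m_2)\leq2/\sqrt3$ on the torus where
$H=-2\pi/\sigma$.

The meridians have intersection number $\pm p$, so
$\Ext(m_1)\,\Ext(m_2)\geq p^2$ on every flat torus. Since
$\log\Ext(m_2)$ is $1$--Lipschitz on the hyperbolic plane, we conclude
that $D\geq\log(3p^2/4)$. Together with \eqref{e:D} this gives
$1+2\pi/\sigma\geq(\sqrt3\,p/2)^{\sqrt3/2}$, and the claim follows.
\end{proof}

\end{document}
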